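\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hH}{\mathbb{H}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BE}{\mathrm{BE}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathfrak{p}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
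\DeclareMathOperator{\capa}{cap}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Intersection and disconnection probabilities of\\ several Brownian excursions on an annulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take $k$ independent Brownian excursions across an annulus, and attach to each the clusters that it meets in a Brownian loop soup of central charge $c\in[0,1]$. We give a closed formula for the probability that the resulting sets are disjoint and do not disconnect the two boundary circles. More generally, on the non-disconnection event we determine the joint law of the intersection pattern and of the extremal distances across the remaining gaps, in terms of a Virasoro conformal block of central charge $26-c$. The total mass for $k=1$ and $c=0$ is the formula of Cai, Fu, Sun and Xie. The proof is a change of variables given by Koenigs linearization, whose Jacobian produces the Dedekind eta function.
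\end{abstract}

\section{Introduction}

Brownian paths crossing a long annulus are unlikely to avoid each other, or to leave a passage between the two boundary circles. The decay rates are the intersection and disconnection exponents of Lawler, Schramm and Werner~\cite{LSW01}. Much less is known when the modulus is fixed. Let $\A_\tau=\{e^{-2\pi\tau}<|z|<1\}$. Run a planar Brownian motion from $0$ until it reaches the unit circle, and call its part after the last visit to the inner circle an \emph{excursion across} $\A_\tau$. Write $\eta(2i\tau)=e^{-\pi\tau/6}\prod_{n\ge1}(1-e^{-4\pi n\tau})$. The problem for a single excursion was solved using Liouville quantum gravity (LQG).

\begin{theorem}[Cai--Fu--Sun--Xie~\cite{CFSX25}]\label{thm:cfsx}
An excursion across $\A_\tau$ fails to disconnect the two boundary circles with probability
\[
\frac{8\tau}{\sqrt3\,\eta(2i\tau)}\sum_{n\ge1}(-1)^{n-1}n\sin\Big(\frac{2\pi n}{3}\Big)e^{-2\pi n^2\tau/3}.
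\]
\end{theorem}

We solve the problem for any number of excursions, with or without a loop soup. Fix $c\in[0,1]$, and define $\kappa\in[8/3,4]$ and $\theta\in[0,\pi/3]$ by
\[
c=\frac{(3\kappa-8)(6-\kappa)}{2\kappa},\qquad \theta=\pi\Big(1-\frac\kappa4\Big).
\]
Under $\P_\tau$, let $W_1,\dots,W_k$ be independent excursions across $\A_\tau$, and take an independent Brownian loop soup in $\A_\tau$ of central charge $c$. Let $\cK_i$ be the closure of the union of $W_i$ and the loop clusters that it meets. For $c=0$ this is just the trace of $W_i$. Let $G$ be the event that some path in $\ol\A_\tau\setminus\bigcup_i\cK_i$ joins the two circles. Define the Gegenbauer polynomials by $\sum_{n\ge0}C^{(k)}_n(x)z^n=(1-2xz+z^2)^{-k}$.

\begin{theorem}\label{thm:closed}
Let $P_k(\tau)$ be the probability that $G$ holds and $\cK_1,\dots,\cK_k$ are pairwise disjoint. For all $k\ge1$, $c\in[0,1]$ and $\tau>0$,
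\begin{equation}\label{eq:closed}
P_k(\tau)=\frac{(k-1)!\,\sqrt{\kappa\tau}}{2\big(\sqrt{2\tau}\,\eta(2i\tau)\big)^{1-c}}
\Big(\frac{\pi\kappa\tau\sin\theta}{\theta}\Big)^{k}\sum_{n\ge k}n\,C^{(k)}_{n-k}(\cos\theta)\,e^{-\pi\kappa n^2\tau/4},
\end{equation}
where $\sin\theta/\theta=1$ if $\theta=0$.
\end{theorem}

For $k\ge2$ disjointness already implies $G$. So $k\ge2$ excursions across $\A_\tau$ avoid each other with probability
\[
\frac{(k-1)!\,(4\sqrt3\,\tau)^k}{\sqrt3\,\eta(2i\tau)}\sum_{n\ge k}n\,C^{(k)}_{n-k}(\tfrac12)\,e^{-2\pi n^2\tau/3}.
\]
For $k=1$ this expression is that of Theorem~\ref{thm:cfsx}, because $C^{(1)}_{n-1}(\cos\theta)=\sin(n\theta)/\sin\theta$. As $\tau\to\infty$, \eqref{eq:closed} gives
\[
P_k(\tau)\sim\frac{k!\sqrt\kappa}{2^{(3-c)/2}}\Big(\frac{\pi\kappa\sin\theta}{\theta}\Big)^k\tau^{k+c/2}e^{-2\pi\tau\xi_k},\qquad \xi_k=\frac{\kappa k^2}{8}-\frac{1-c}{12}.
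\]
This agrees with the exponent $(4k^2-1)/12$ of~\cite{LSW01} when $c=0$, and with Qian's generalized disconnection exponent $1-2/\kappa$~\cite{Qia21} when $k=1$.

Our second theorem allows the sets to intersect, and also describes what they leave uncovered. Call the connected components of $\bigcup_i\cK_i$ \emph{bundles}. Call a component of $\ol\A_\tau\setminus\bigcup_i\cK_i$ a \emph{gap} if it meets both circles. On $G$, bundles and gaps alternate around the annulus. Each gap can be mapped conformally onto the upper half-plane $\hH$ so that its arcs on the inner and outer circles become $(-\infty,0)$ and $(X,1)$. We call $X\in(0,1)$ its \emph{cross-ratio}. The extremal distance between the two circles within the gap is ${}_2F_1(\frac12,\frac12;1;X)/{}_2F_1(\frac12,\frac12;1;1-X)$.

Let $\bB=(B_1,\dots,B_d)$ be an ordered partition of $\{1,\dots,k\}$ into nonempty sets. Let $G_\bB$ be the event that $G$ holds and that the bundles are $\bigcup_{i\in B_j}\cK_i$, $1\le j\le d$, in clockwise cyclic order. On $G_\bB$, let $X_j$ be the cross-ratio of the gap which follows the $j$th bundle. Throughout the paper,
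\[
t=\pi/\tau,\qquad q=e^{-t},\qquad (q)_\infty=\prod_{n\ge1}(1-q^n).
\]
For $s>0$, let $\cF_s(x)=x^{s-1}\sum_{N\ge0}\beta_N(s)x^N$ be the four-point Virasoro conformal block with central charge $26-c$, internal weight $1+s$ and all external weights $1$. Its coefficients are rational functions of $s$ and $c$; see Definition~\ref{def:block}. Put
\begin{equation}\label{eq:Z}
Z_s(\alpha)=\sum_{N\ge0}\frac{\beta_N(s)}{s+N-\alpha},\qquad
\Pi_s(dx)=\frac{\cF_s(x)\,dx}{Z_s(0)},\qquad
\sum_{n\ge1}\sfb_n(s)\frac{\alpha^n}{n!}=1-\frac{Z_s(0)}{Z_s(\alpha)}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $c\in[0,1]$ and $s>0$. The series $Z_s(\alpha)$ converges for $\alpha<s$, and $\Pi_s$ is a probability measure on $(0,1)$. For every $k\ge1$, every $\bB$ and all Borel functions $f_j\ge0$,
\begin{equation}\label{eq:main}
\int_0^\infty \E_{\pi/t}\Big[\prod_{j=1}^d f_j(X_j);\,G_\bB\Big]\,t^{k-1}(q)_\infty^{1-c}\,e^{-st}\,dt=\prod_{j=1}^d\sfb_{|B_j|}(s)\,\Pi_s[f_j].
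\end{equation}
\end{theorem}

The transform can be inverted at every $\tau$, not only at almost every $\tau$; see the end of Section~\ref{sec:given}. Already for $k=1$ and $c=0$, Theorem~\ref{thm:main} gives the whole law of the extremal distance between the circles in the complement of the excursion, whereas Theorem~\ref{thm:cfsx} gives the probability that this distance is finite. Summing over $\bB$ gives the non-intersection probabilities for packets of excursions of arbitrary sizes. It also gives the direct analogue of Theorem~\ref{thm:cfsx} for $k$ paths.

\begin{corollary}\label{cor:disc}
For $k$ excursions and every $s>0$,
\[
\int_0^\infty\P_{\pi/t}[G]\,t^{k-1}(q)_\infty^{1-c}\,e^{-st}\,dt=\frac{\partial^k}{\partial\alpha^k}\log Z_s(\alpha)\Big|_{\alpha=0}.
\]
\end{corollary}

The closest earlier work is~\cite{CFSX25}. It builds on the LQG method for annuli of Ang, Remy and Sun~\cite{ARS22}, which was applied to percolation in~\cite{SXZ24}. Two cases of Theorem~\ref{thm:closed}, namely $k=1$ with $c>0$ and $k\ge2$ with $c=0$, are proposed in~\cite[Section 1.2]{CFSX25} as subjects of future papers, without formulas. Manuscripts with matching titles appear in the bibliography of~\cite{Cai26}; we have not seen them. For crossings of the loop soup itself, see~\cite{MKS26}. Jin, Sun and Wu~\cite{JSW26} obtain annulus partition functions and conformal blocks for conformal loop ensembles from the spectral resolution of~\cite{BJ24}, which they assume to extend to their observables. No spectral resolution is used here.

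\subsection{Proof strategy based on Koenigs linearization}

The annulus $\A_\tau$ is the quotient of $\hH$ by $z\mapsto qz$. A configuration which does not disconnect lifts to a set $K$ joining $\R_-$ to $\R_+$ and surrounding its own dilate $qK$. This constraint ties $K$ to itself, and our first step removes it.

Suppose instead that $K$ is any set joining $(-1,0)$ to $(0,1)$ in the upper half of the unit disk $\D$. Together with its mirror image it encloses a domain containing $0$. Let $f$ be the Riemann map of that domain, and suppose $f'(0)=q$. By Koenigs' theorem there is a univalent $\phi$ on $\D$ with $\phi\circ f=q\phi$. Then $\phi(K)$ surrounds $q\phi(K)$. For a fixed $\phi$ the map $K\mapsto\phi(K)$ would preserve our measures, by conformal invariance. Since $\phi$ depends on $K$, there is a Jacobian. We show that it equals $(q)_\infty$, because $\phi\mapsto\phi-q^{-1}\phi\circ f$ acts triangularly on Taylor coefficients with diagonal entries $1-q^n$. Thus annulus probabilities are densities of conformal radii (Theorem~\ref{thm:trace}).

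Conformal radii multiply when one configuration is nested in another, a principle also used in~\cite{AHS24}. This gives the product in~\eqref{eq:main}. To identify its factors we differentiate the conformal restriction property. Deriving Virasoro relations in this way is an idea from~\cite{FW03}, developed for loop measures in~\cite{CP14,BJ24,GQW24}. In our setting the relations take place in the Kirillov--Yuriev representation~\cite{KY88} with central charge $26-c$.

The proof of Theorem~\ref{thm:main} does not use LQG. Theorem~\ref{thm:closed} needs in addition a closed form for $\sfb_1(s)$. We deduce it from an SLE moment formula of Ang, Holden and Sun~\cite{AHS24}, whose proof does use LQG.

\subsection{Outlook}
\begin{itemize}
\item For $n\ge2$ we know $\sfb_n(s)$ only through~\eqref{eq:Z}. Its behavior as $s\to\infty$ should give sharp asymptotics in Corollary~\ref{cor:disc}. We have not carried this out.
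\item The Jacobian computation uses little beyond conformal restriction. It would be natural to try it on percolation interfaces crossing an annulus, and on SLE loops in a torus.
\end{itemize}

\noindent\textbf{Organization of the paper.} Section~\ref{sec:pre} sets up the measures and recalls conformal blocks. Section~\ref{sec:koenigs} carries out the change of variables. Theorem~\ref{thm:main} and Corollary~\ref{cor:disc} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:closed} in Section~\ref{sec:closed}.

\section{Preliminaries}\label{sec:pre}

For a measure $M$, possibly infinite, $M[F;E]$ stands for $\int_EF\,dM$. We put $\R_-=(-\infty,0)$ and $\R_+=(0,\infty)$.

\subsection{Brownian excursions and loop soups}

We refer to~\cite[Chapter 5]{Law05} and~\cite{LW04} for the basic facts in this subsection. Let $\BE_\hH$ be the measure on paths obtained by choosing $x<0<y$ with density $(y-x)^{-2}$ and then running a Brownian excursion in $\hH$ from $x$ to $y$. It is dilation invariant, and $\log|x|$ is distributed according to Lebesgue measure. The map
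\[
\pr(z)=\exp(2i\tau\log z)
\]
is a covering of $\ol\A_\tau$ by $\ol\hH\setminus\{0\}$, with deck group generated by $z\mapsto qz$. Moving towards $0$ in $\hH$ corresponds to turning clockwise. The image under $\pr$ of $\BE_\hH$ restricted to $\{q\le|x|<1\}$ is $t$ times the law of an excursion across $\A_\tau$. We denote it by $\BE_{\A_\tau}$.

A \emph{channel} is a relatively open subset $D$ of $\ol\hH\setminus\{0\}$ or of $\ol\A_\tau$. Let $\BE_D$ be the excursion measure restricted to paths in $D$. It is invariant under conformal maps between channels which match the starting arcs and the ending arcs. Up to time reversal, it is also invariant under those which exchange them. In particular, a gap of cross-ratio $X$ has excursion mass
\begin{equation}\label{eq:gapmass}
\int_X^1\int_{-\infty}^0\frac{dx\,dy}{(y-x)^2}=\log\frac1X .
\end{equation}

The Brownian loop measure is $\int d^2z\int_0^\infty\frac{dT}{2\pi T^2}\P^{z,z}_T$ with the root forgotten, where $\P_T^{z,z}$ is the bridge law. It is conformally invariant. Write $\Lambda_D(A,A')$ for the mass of loops in the interior of $D$ which meet both $A$ and $A'$. The loops in $\hH$ which meet a given bounded set and have diameter at least $\delta>0$ have finite mass. The loop soup of central charge $c$ in $D$ is the Poisson process of loops in the interior of $D$ whose intensity is $c/2$ times the loop measure.

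Sample $W_1,\dots,W_k$ from $\BE_D^{\otimes k}$, and independently a loop soup in $D$. Let $K_i$ be the closure of the union of $W_i$ and the clusters that it meets. Let $\mu_D=\mu_{D,k}$ be the resulting measure on $K=(K_1,\dots,K_k)$. We also write $K$ for $\bigcup_iK_i$. Thus $\mu_{\A_\tau}$ is $t^k$ times the law of $(\cK_1,\dots,\cK_k)$. For $D=\ol\hH\setminus\{0\}$ we simply write $\mu$.

\begin{lemma}\label{lem:basic}
Let $D$ be $\ol\A_\tau$, or a channel whose interior has simply connected components.
\begin{enumerate}
\item[(i)] Under $\mu_D$, almost everywhere, each $K_i$ is a compact subset of $D$ which meets $\partial D$ only at the endpoints of $W_i$.
\item[(ii)] For every channel $D'\subset D$, we have $\mu_D=e^{-\frac c2\Lambda_D(K,D\setminus D')}\mu_{D'}$ on $\{K\subset D'\}$.
\item[(iii)] Split a sample of $\mu_{D,k+n}$ into its first $k$ sets $K'$ and its last $n$ sets $K''$. Restricted to $\{K'\cap K''=\emptyset\}$, the measure $\mu_{D,k+n}$ equals $\mu_{D,k}(dK')\,\mu_{D\setminus K',n}(dK'')$.
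\end{enumerate}
\end{lemma}

\begin{proof}
These facts are standard, and we recall the reasons. For $c\le1$, the clusters of a loop soup in $\D$ have closures inside $\D$, and only finitely many outermost clusters have diameter above any given $\delta>0$~\cite{SW12}. Hence attaching clusters to a compact subset of $\ol\D$ and taking the closure adds no point of $\partial\D$. This gives (i) in the simply connected case, by conformal invariance. For the annulus, view its soup as part of a soup in $\D$, and also as part of a soup outside the inner circle.

For (ii), suppose all $W_i$ lie in $D'$, and build $\tilde K$ using only the loops in $D'$. The other loops are independent of $\tilde K$. If none of them meets $\tilde K$, then $K=\tilde K$. If one of them meets $\tilde K$, then it surrounds its hitting point by arbitrarily small circuits. It therefore meets one of the paths or loops that make up $\tilde K$, and $K\not\subset D'$.

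For (iii), take disjoint channels $D_1,D_2\subset D$. By (ii), on $\{K'\subset D_1,K''\subset D_2\}$ both measures equal $e^{-c\lambda/2}\mu_{D_1}\otimes\mu_{D_2}$. Here $\lambda$ is the mass of loops in $D$ which meet $K'\cup K''$ and are not contained in $D_1\cup D_2$. By (i), countably many such events carry both measures.
\end{proof}

\subsection{Configurations in the half-plane}

Let $\cX_k$ be the space of $k$-tuples of continua in $\ol\hH$, each meeting $\R$ in exactly two points, one negative and one positive. We give it the Hausdorff metric. For $K\in\cX_k$, let $K^*$ be the union of $K$ and its mirror image in $\R$. Let $U_K$ be the component of $\C\setminus K^*$ containing $0$; it is bounded and simply connected. Let $f_K:\D\to U_K$ be the conformal map with $f_K(0)=0$ and $f_K'(0)>0$. Set
\[
\CR(K)=f_K'(0),\qquad g_K=f_K/\CR(K).
\]
Then $g_K$ lies in the compact class $\cS$ of univalent functions $z+O(z^2)$ on $\D$ with real coefficients.

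A \emph{symmetric domain} is a simply connected domain $U\ni0$ invariant under conjugation. We write $\mu_U$ for the measure in the channel $U\cap\ol\hH\setminus\{0\}$. By Lemma~\ref{lem:basic},
\begin{equation}\label{eq:w}
\mu_U=w(K,U)\,\mu,\qquad\text{where}\quad w(K,U):=\one_{K\subset U}\,e^{\frac c2\Lambda_\hH(K,\hH\setminus U)}.
\end{equation}
Call a univalent map $p$ on $U$ \emph{admissible} if it commutes with conjugation, $p(0)=0$ and $p'(0)>0$. Such a map sends $\mu_U$ to $\mu_{p(U)}$, and $f_{p(K)}=p\circ f_K$ for $K\subset U$. A Borel set $E\subset\cX_k$ is \emph{invariant} if $\one_E(p(K))=\one_E(K)$ for all such $U$, $p$ and $K$.

Let $x_1$ be the negative point of $K_1$. For $a>0$ define a measure on $\{\CR=a\}$ by
\[
\mu^a[F]=\mu\big[F(aK/\CR(K));\,1\le|x_1|<e\big].
\]
For $k=1$ this is a probability measure. Dilation invariance and Fubini's theorem give
\begin{equation}\label{eq:slice}
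\mu=\int_0^\infty\mu^a\,\frac{da}a .
\end{equation}
Moreover $\mu^a[K\subset R\D]<\infty$ for every $R$. Indeed, it is at most $\mu[a\le\CR\le ea,\,K\subset eR\D]$, and on that event all endpoints have modulus in $[a/4,eR]$ by Koebe's theorem.

\subsection{Virasoro conformal blocks}

The Virasoro relations with central charge $C$ are $[L_m,L_n]=(m-n)L_{m+n}+\frac C{12}(m^3-m)\delta_{m+n,0}$. We always take
\[
C=26-c,\qquad h=1+s.
\]
Consider the Verma module with highest weight $h$ and highest weight vector $\omega_0$. It has a symmetric bilinear form with $\langle\omega_0,\omega_0\rangle=1$, for which $L_{-n}$ is adjoint to $L_n$. Since $C>1$ and $h>0$, this form is positive definite and the module is irreducible~\cite{KR87}.

\begin{definition}[\cite{BPZ84}]\label{def:block}
For $N\ge1$, let $\omega_N$ be the unique vector of level $N$ such that
\begin{equation}\label{eq:omega}
L_n\omega_N=(s+N)\,\omega_{N-n},\qquad 1\le n\le N.
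\end{equation}
The coefficients of $\cF_s$ are $\beta_N(s)=\langle\omega_N,\omega_N\rangle\ge0$.
\end{definition}

For example, $\beta_0=1$, $\beta_1=h/2$ and
\[
\beta_2=\frac{h(h+1)^2}{4(2h+1)}+\frac{(h+1)^2(h+2)^2}{2(2h+1)\big(C(2h+1)+2h(8h-5)\big)}.
\]

We need a concrete model of the module. Let $\cA=\R[a_1,a_2,\dots]$, graded by $\deg a_j=j$, and put $\varphi(z)=z+a_1z^2+a_2z^3+\cdots$. Define derivations $D_n$ of $\cA$ through their action on the coefficients of $\varphi$:
\begin{gather*}
D_n\varphi=z^{n+1}\varphi'\quad(n\ge1),\qquad D_0\varphi=z\varphi'-\varphi,\qquad D_{-1}\varphi=\varphi'-1-2a_1\varphi,\\
D_{-2}\varphi=\varphi'/z-1/\varphi-3a_1-(4a_2-a_1^2)\varphi .
\end{gather*}

\begin{proposition}[\cite{KY88}; see also~\cite{AN08}]\label{prop:KY}
There is a representation of the Virasoro algebra on $\cA$ with central charge $C$, in which $L_n=D_n$ for $n\ge1$ and
\[
L_0=D_0+h,\qquad L_{-1}=D_{-1}+2ha_1,\qquad L_{-2}=D_{-2}+h(4a_2-a_1^2)+\tfrac C2(a_2-a_1^2).
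\]
\end{proposition}

The homomorphism from the Verma module to $\cA$ with $\omega_0\mapsto1$ is injective by irreducibility. It is then bijective, since the graded dimensions agree. We identify the two modules.

\section{Annulus probabilities from Koenigs linearization}\label{sec:koenigs}

A \emph{lift} of the annulus configuration is a $K\in\cX_k$ such that $\pr(K_i)=\cK_i$ for all $i$ and $qK\subset U_K$. For a dilation invariant event $E$, let $N_E$ be the number of lifts in $E$, counted modulo $K\sim qK$. Put $y(K)=\max(K\cap\R)$. This section proves the following identity.

\begin{theorem}\label{thm:trace}
For every invariant event $E\subset\cX_k$ and every $\tau>0$,
\begin{equation}\label{eq:trace}
t^{k-1}(q)_\infty^{1-c}\,\E_\tau[N_E]=\mu^q[w(K,\D);E]=\mu^1\big[\{4q\,y(K)<1\}\cap E\big].
\end{equation}
This is a nondecreasing, left-continuous function of $t$, with Laplace transform $\mu_\D[\CR^s;E]$.
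\end{theorem}

There are two ingredients. The first is the Jacobian formula. An integrand containing $w$ is understood to vanish where $w$ does.

\begin{proposition}\label{prop:jacobian}
Let $q\in(0,1)$, let $F\ge0$ be Borel, and let $g\in\cS$ be fixed. Then
\begin{align}
\mu^q[F(K)\,w(K,\D)]&=\mu^q\big[F(g^{-1}(K))\,w(K,g(\D))\big],\label{eq:fixed}\\
\mu^q[F(K)\,w(K,\D)]&=(q)_\infty\,\mu^q\big[F(g_K^{-1}(K))\,w(K,g_K(\D))\big].\label{eq:moving}
\end{align}
\end{proposition}

The second compares the annulus with its universal cover.

\begin{proposition}\label{prop:lift}
If $E$ is dilation invariant, then $t^{k-1}\E_\tau[N_E]=(q)_\infty^c\,\mu^q[w(K,q^{-1}U_K);E]$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:trace} given Propositions~\ref{prop:jacobian} and~\ref{prop:lift}]
Under $\mu^q$ we have $g_K(\D)=q^{-1}U_K$. So the first equality follows from Proposition~\ref{prop:lift} and~\eqref{eq:moving} with $F=\one_E$. Next take $g(z)=z/(1+z)^2$ in~\eqref{eq:fixed}. The domain $g(\D)=\C\setminus[1/4,\infty)$ contains $\hH$, so $w(K,g(\D))=\one_{y(K)<1/4}$. This gives the second equality. Monotonicity and left-continuity can be read from the last expression in~\eqref{eq:trace}. The Laplace transform of the middle one is computed by~\eqref{eq:w} and~\eqref{eq:slice}.
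\end{proof}

\subsection{Proof of Proposition~\ref{prop:jacobian}}

Fix $0<r_0<r<r_1<1$, and let $\|\cdot\|$ be the supremum norm on $r_1\D$. Let $\cU$ be the set of holomorphic functions $p$ on $\D$ with real coefficients and $p(0)=0$, such that $\|p-g\|\le\delta$ for some $g\in\cS$. By compactness of $\cS$ and Cauchy's estimates, we can choose $\delta>0$ so small that every $p\in\cU$ satisfies $p'(0)>0$ and
\begin{equation}\label{eq:bilip}
\delta|z-z'|\le|p(z)-p(z')|\le\delta^{-1}|z-z'|\qquad\text{on }r\ol\D.
\end{equation}
In particular $p$ is admissible on $r\D$. For $F$ vanishing outside $\{K\subset r_0\D\}$, put
\[
\Psi_F(p,K)=F(p^{-1}(K))\,w(K,p(r\D)).
\]

\begin{lemma}\label{lem:cont}
If $F$ is bounded, then $\Psi_F$ is bounded and vanishes unless $K\subset\delta^{-1}\D$. If $F$ is also continuous, then for each $K$ the function $(p,\lambda)\mapsto\Psi_F(p,\lambda K)$ is continuous on $\cU\times\R_+$.
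\end{lemma}

\begin{proof}
If $\Psi_F(p,K)\ne0$ then $K\subset p(r_0\D)\subset\delta^{-1}\D$. By~\eqref{eq:bilip}, the loops counted in $w$ then have diameter at least $\delta(r-r_0)$, so their mass is bounded uniformly.

Let $(p_j,\lambda_j)\to(p,\lambda)$. If $\lambda K\not\subset p(r\D)$, then $\lambda_jK\not\subset p_j(r_0\D)$ for large $j$, and the values in question vanish. Otherwise $\lambda_jK\subset p_j(r\D)$ for large $j$, and $p_j^{-1}(\lambda_jK)\to p^{-1}(\lambda K)$. The mass of loops meeting $K$ and leaving $\lambda_j^{-1}p_j(r\D)$ converges as well. This follows from dominated convergence, since almost every loop which touches the analytic curve $\lambda^{-1}p(r\partial\D)$ crosses it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:jacobian}]
In Steps 1 and 2, $F\ge0$ vanishes outside $\{K\subset r_0\D\}$.

\emph{Step 1: a fixed map.} Let $p\in\cU$ with $p'(0)=1$. We claim that for every $q$,
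\begin{equation}\label{eq:step1}
\mu^q[\Psi_F(\id,K)]=\mu^q[\Psi_F(p,K)].
\end{equation}
The map $p$ sends $\mu_{r\D}$ to $\mu_{p(r\D)}$ and preserves $\CR$. By~\eqref{eq:w} and~\eqref{eq:slice}, the claim therefore holds for almost every $q$. If $F$ is bounded and continuous, both sides are continuous in $q$ by Lemma~\ref{lem:cont}, since $\mu^q$ is a dilate of $\mu^1$. For such $F$ the claim thus holds for every $q$. Both sides integrate $F$ against finite measures on the open set $\{K\subset r_0\D\}$, so it extends to Borel $F$.

\emph{Step 2: averaging over polynomials.} Let $F$ be bounded and continuous. Let $V_N$ be the real span of $z^2,\dots,z^N$, with Lebesgue measure on the coefficients. Let $\chi_\eps$ be the uniform probability density on the $\eps$-ball of $V_N$ around $0$. Write $[g]_N$ for the Taylor polynomial of degree $N$. Take $N$ so large that $\|g-[g]_N\|\le\delta/2$ for all $g\in\cS$.

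For $K\subset r_0\D$ with $\CR(K)=q$, define an affine map $T_K:z+V_N\to V_N$ by
\[
T_Kp=p-q^{-1}[p\circ f_K]_N .
\]
Its linear part sends $z^n$ to $(1-q^{n-1})z^n$ plus terms of higher degree. Hence its determinant is $\prod_{n=1}^{N-1}(1-q^n)$. Since $|f_K|\le1$, the linear part and its inverse are bounded uniformly in $K$, for fixed $N$ and $q$.

The map $f_K$ is a univalent self-map of $\D$ fixing $0$, with multiplier $q\in(0,1)$. By Koenigs' theorem~\cite[Chapter 6]{Sha93}, the rescaled iterates $q^{-j}f_K^{\circ j}$ converge to some $\phi_K\in\cS$ with $\phi_K\circ f_K=q\phi_K$. Therefore $T_K[\phi_K]_N=0$. It follows that for small $\eps$, uniformly in $K$, the function $p\mapsto\chi_\eps(T_Kp)$ is supported in $\cU$. The same is true of $p\mapsto\chi_\eps(p-[g_K]_N)$, for every $K\in\cX_k$.

If $p\in(z+V_N)\cap\cU$, then $q^{-1}p\circ f_K=g_{p(K)}$, so $T_Kp=p-[g_{p(K)}]_N$. Apply~\eqref{eq:step1} to the function $F(K)\chi_\eps(T_Kp)$ to get
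\[
\mu^q\big[\Psi_F(\id,K)\,\chi_\eps(T_Kp)\big]=\mu^q\big[\Psi_F(p,K)\,\chi_\eps(p-[g_K]_N)\big].
\]
Integrate over $p\in(z+V_N)\cap\cU$ and exchange the order of integration:
\[
\frac{\mu^q[\Psi_F(\id,K)]}{\prod_{n=1}^{N-1}(1-q^n)}=\mu^q\Big[\int_{V_N}\Psi_F([g_K]_N+v,K)\,\chi_\eps(v)\,dv\Big].
\]
Let $\eps\to0$ and then $N\to\infty$. By Lemma~\ref{lem:cont} and dominated convergence,
\begin{equation}\label{eq:step2}
\mu^q[\Psi_F(\id,K)]=(q)_\infty\,\mu^q[\Psi_F(g_K,K)].
\end{equation}
As in Step 1, this extends to Borel $F$.

\emph{Step 3: removing the cutoff.} For $g\in\cS$ and $K\subset r\D$, conformal invariance of the loop measure gives
\[
\frac{w(K,\D)}{w(K,r\D)}=\frac{w(g(K),g(\D))}{w(g(K),g(r\D))}.
\]
Replace $F$ by $F\,w(\cdot,\D)/w(\cdot,r\D)$ in~\eqref{eq:step1} with $p=g$, and in~\eqref{eq:step2}. This yields~\eqref{eq:fixed} and~\eqref{eq:moving} for $F$ vanishing outside $\{K\subset r_0\D\}$. Let $r_0\uparrow1$ and use monotone convergence.
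\end{proof}

\subsection{Proof of Proposition~\ref{prop:lift}}

The comparison of loop masses below is of the kind used by Lawler~\cite{Law11} for annulus SLE.

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
View $\A_\tau$ as a flat cylinder of height $\pi$ and circumference $t$. Its heat kernel is the sum of the translates of the heat kernel of the strip. So its contractible loops are the projections of loops in $\hH$, with each orbit under $z\mapsto qz$ counted once. Its non-contractible loops have mass
\begin{equation}\label{eq:noncontr}
\sum_{j\ne0}\sum_{n\ge1}\int_0^\infty\frac{t\,e^{-j^2t^2/(2T)}}{\sqrt{2\pi T}}\,e^{-n^2T/2}\,\frac{dT}T=\sum_{j\ne0}\sum_{n\ge1}\frac{q^{n|j|}}{|j|}=-2\log(q)_\infty .
\end{equation}

Define a measure on $\cX_k$ by $\tilde\mu[F]=t^k\,\E_\tau[\sum_KF(K)]$, where the sum runs over all lifts. We claim that
\begin{equation}\label{eq:tilde}
\tilde\mu=(q)_\infty^c\,w(K,q^{-1}U_K)\,\mu .
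\end{equation}
The proposition follows by evaluating both sides on $E\cap\{q\le|x_1|<1\}$. The left side gives $t^k\E_\tau[N_E]$. By dilation invariance, the right side gives $t\,(q)_\infty^c\,\mu^q[w(K,q^{-1}U_K);E]$.

Both sides of~\eqref{eq:tilde} are carried by $\{qK\subset U_K\}$. Let $\gamma$ be a simple polygonal arc with rational vertices which joins $\R_-$ to $\R_+$ through $\hH$ and is disjoint from $q\gamma$. Let $D_\gamma$ be the channel strictly between $\gamma$ and $q\gamma$. The event $\{qK\subset U_K\}$ is the union of the countably many events $\{K\subset D_\gamma\}$: given $K$, choose $q\gamma$ inside $U_K$ so that it surrounds $qK$. It is enough to prove~\eqref{eq:tilde} on one such event.

The map $\pr$ is a conformal bijection from $D_\gamma$ onto $\ol\A_\tau\setminus\pr(\gamma)$. By Lemma~\ref{lem:basic}(ii), on $\{K\subset D_\gamma\}$ we have
\[
\tilde\mu=e^{-\frac c2\Lambda_{\A_\tau}(\pr(K),\pr(\gamma))}\mu_{D_\gamma},\qquad \mu=e^{-\frac c2\Lambda_\hH(K,\gamma\cup q\gamma)}\mu_{D_\gamma}.
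\]
Also $w(K,q^{-1}U_K)=e^{\frac c2\Lambda_\hH(K,q^{-1}K)}$ on this event. So~\eqref{eq:tilde} follows from
\begin{equation}\label{eq:count}
\Lambda_{\A_\tau}(\pr(K),\pr(\gamma))=-2\log(q)_\infty+\Lambda_\hH(K,\gamma\cup q\gamma)-\Lambda_\hH(K,q^{-1}K).
\end{equation}
Every non-contractible loop meets $\pr(K)$ and $\pr(\gamma)$, which accounts for the first term by~\eqref{eq:noncontr}. Now fix a loop in $\hH$. In the sequence $\dots,q^{-1}K,\gamma,K,q\gamma,qK,\dots$ each set separates the earlier ones from the later ones, so the sets met by the loop are consecutive. Suppose it meets $n\ge1$ copies of $K$ and at least one copy of $\gamma$. Then its orbit is counted once on the left of~\eqref{eq:count}. Exactly $n$ loops of the orbit meet $K$ and $\gamma\cup q\gamma$, and exactly $n-1$ meet $K$ and $q^{-1}K$. Any other orbit contributes to none of the terms. This proves~\eqref{eq:count}.
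\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Fix $s>0$. Put $\sm_0=1$ and $\sm_n=\mu_{\D,n}[\CR^s]$ for $n\ge1$. Theorem~\ref{thm:trace} with $k=1$ gives $0<\sm_1\le1/s$. The input which brings in the conformal block is the following.

\begin{proposition}\label{prop:moments}
The series defining $\cF_s$ converges on $(0,1)$, and its sum is integrable. For every $n\ge0$ we have $\sm_n=\Pi_s[(\log\frac1x)^n]$.
\end{proposition}

We deduce Theorem~\ref{thm:main} from it in Section~\ref{sec:given}, and prove it in Sections~\ref{sec:block} and~\ref{sec:ward}.

\subsection{Proof of Theorem~\ref{thm:main} given Proposition~\ref{prop:moments}}\label{sec:given}

Write $K'\succ K''$ if $K''\subset U_{K'}$. The connected components of any $K\in\cX_k$ are totally ordered by $\succ$.

\begin{lemma}\label{lem:mult}
For invariant events $E'\subset\cX_k$ and $E''\subset\cX_n$,
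\[
\mu_{\D,k+n}[\CR^s;\,K'\in E',\,K''\in E'',\,K'\succ K'']=\mu_{\D,k}[\CR^s;E']\;\mu_{\D,n}[\CR^s;E''].
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(iii), the measure on $\{K'\succ K''\}$ is $\mu_\D(dK')\mu_{U_{K'}}(dK'')$. So the pair $(K',f_{K'}^{-1}(K''))$ has measure $\mu_\D\otimes\mu_\D$. The conformal radius of the whole configuration is $\CR(K'')=\CR(K')\,\CR(f_{K'}^{-1}(K''))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\beta_N\ge0$, we have $Z_s(\alpha)=\int_0^1x^{-\alpha}\cF_s(x)\,dx$ for $\alpha<s$. This is finite by Proposition~\ref{prop:moments}, which proves the first assertions. The same proposition gives $\sum_n\sm_n\alpha^n/n!=Z_s(\alpha)/Z_s(0)$ for $|\alpha|<s$.

Put $\tilde\sfb_n=\mu_{\D,n}[\CR^s;K\text{ is connected}]$. Splitting off the outermost component and using Lemma~\ref{lem:mult}, we get $\sm_n=\sum_{j=1}^n\binom nj\tilde\sfb_j\sm_{n-j}$. Comparison with~\eqref{eq:Z} shows that $\tilde\sfb_n=\sfb_n(s)$.

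Fix integers $n_1,\dots,n_d\ge0$. Add further excursions, indexed by disjoint sets $B_1',\dots,B_d'$ with $|B_j'|=n_j$, and put $k'=k+\sum_jn_j$. Let $G'$ be the event that the first $k$ sets satisfy $G_\bB$, and that $\cK_i$ lies in their $j$th gap whenever $i\in B_j'$. By Lemma~\ref{lem:basic}(i),(iii) and~\eqref{eq:gapmass},
\begin{equation}\label{eq:probe}
t^{k'}\,\P_\tau[G']=t^k\,\E_\tau\Big[\prod_j\Big(\log\frac1{X_j}\Big)^{n_j};G_\bB\Big].
\end{equation}
Write $K_B=(K_i)_{i\in B}$. Let $E\subset\cX_{k'}$ be the invariant event that each $K_{B_j}$ has connected union and
\[
K_{B_1}\succ K_{B_1'}\succ K_{B_2}\succ\dots\succ K_{B_d}\succ K_{B_d'},
\]
with empty groups omitted. We have $N_E=\one_{G'}$. Indeed, any lift lies in some $D_\gamma$, where $\pr$ is injective, so a lift in $E$ forces $G'$. Conversely, on $G'$ the first bundle has a connected preimage $K_{B_1}$, unique up to powers of $q$. All other sets must be lifted to the region between $K_{B_1}$ and $qK_{B_1}$. This can be done in exactly one way, and the result is a lift in $E$.

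By Theorem~\ref{thm:trace}, \eqref{eq:probe} and Lemma~\ref{lem:mult}, the left side of~\eqref{eq:main} with $f_j(x)=(\log\frac1x)^{n_j}$ equals
\[
\mu_\D[\CR^s;E]=\prod_j\sfb_{|B_j|}(s)\,\sm_{n_j}.
\]
By Proposition~\ref{prop:moments} this is the right side. Thus the two sides of~\eqref{eq:main} define finite measures for $(\log\frac1{X_j})_{j\le d}$ with the same mixed moments. The measure on the right has finite exponential moments near $0$, so the two measures coincide.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:disc}]
A configuration in $G$ with $d$ bundles lies in exactly $d$ of the events $G_\bB$. By~\eqref{eq:main}, the integral is therefore $k!$ times the coefficient of $\alpha^k$ in
\[
\sum_{d\ge1}\frac1d\Big(\sum_{n\ge1}\sfb_n(s)\frac{\alpha^n}{n!}\Big)^d=\log\frac{Z_s(\alpha)}{Z_s(0)}.\qedhere
\]
\end{proof}

For $f_j(x)=(\log\frac1x)^{n_j}$, the function whose Laplace transform is taken in~\eqref{eq:main} is left-continuous, by Theorem~\ref{thm:trace}. It is therefore determined at every $t$. Since $\log\frac1{X_j}\le t$ by~\eqref{eq:gapmass}, these moments determine the law of $(X_1,\dots,X_d)$ on $G_\bB$ for every $\tau$.

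\subsection{The conformal block identification of $\sm_n$}\label{sec:block}

From now on $\mu$ refers to a single excursion. For $K\in\cX_1$, let $\capa(K)$ be the logarithmic capacity of $K^*$, and set $\nu=\capa(K)^{-s}\mu$. Let
\[
\varphi_K:\C\setminus[1,\infty)\to U_K,\qquad \varphi_K=r\varphi,\qquad\varphi(z)=z+a_1z^2+a_2z^3+\cdots,
\]
be the conformal map fixing $0$ with derivative $r=\CR(K)/4$ there. The restriction of $\varphi$ to $\D$ belongs to $\cS$, so each $a_j$ is bounded. Koebe's theorem gives $r\le\mathrm{dist}(0,K)\le4r$, and hence $r\le\capa(K)$. Let $\Q$ be the law of $\varphi$ under $\mu^1$ weighted by $(r/\capa(K))^s$, normalized to be a probability measure. By~\eqref{eq:slice}, the pair $(r,\varphi)$ under $\nu$ has measure
\begin{equation}\label{eq:polar}
\text{const}\cdot r^{-s-1}\,dr\,\Q(d\varphi).
\end{equation}
We regard polynomials $P\in\cA$ as functions of $\varphi$.

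\begin{lemma}\label{lem:ward}
For $P\in\cA$ and $n\in\{1,2\}$, we have $\Q[L_{-n}P]=\Q[(L_0+n-1)P]$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:moments} given Lemma~\ref{lem:ward}]
By Lemma~\ref{lem:mult}, $\sm_n\sm_1$ is the integral of $\CR^s$ over the event $(K_1,\dots,K_n)\succ K_{n+1}$. We compute it again by integrating out the outer $n$ sets first, using Lemma~\ref{lem:basic}(iii). This gives $\sm_n\sm_1=\mu_{\D,1}[\CR^sM^n]$, where $M$ is the excursion mass of the channel between $K$ and the unit semicircle.

The map $\zeta\mapsto-(1-\zeta)^2/(4\zeta)$ sends $\D\cap\hH$ onto $\hH$, the semicircle onto $[0,1]$, and $0$ to $\infty$. It carries $\mu_{\D,1}$ to $\mu$ restricted to $\{y(K)>1\}$, and turns $\CR$ into $1/(4\capa)$. In the new coordinate, \eqref{eq:gapmass} gives $M=\log\frac1X$ with $X=\varphi_K^{-1}(1)$. Hence
\begin{equation}\label{eq:mnm1}
\sm_n\sm_1=4^{-s}\,\nu\big[(\log\tfrac1X)^n;\,y(K)>1\big],\qquad n\ge0.
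\end{equation}
In particular $\nu[y(K)>1]=4^s\sm_1<\infty$. It remains to show that $X$ has density proportional to $\cF_s$ on this event. For $x\in(0,1)$, \eqref{eq:polar} gives
\begin{equation}\label{eq:cdf}
\nu[y(K)>1,\,X<x]=\nu[r\varphi(x)>1]=\text{const}\cdot\Q[\varphi(x)^s].
\end{equation}

Define homogeneous polynomials $\omega_N\in\cA$ of degree $N$ by
\begin{equation}\label{eq:expand}
\varphi(x)^s=s\sum_{N\ge0}\frac{\omega_N}{s+N}\,x^{s+N}.
\end{equation}
For $n\ge1$ the derivation $L_n$ acts on this series as $x^{n+1}\partial_x$. Comparing coefficients gives~\eqref{eq:omega}, and $\omega_0=1$. So these are the vectors of Definition~\ref{def:block}.

We claim that $\Q[P]=\langle\omega_N,P\rangle$ for $P$ homogeneous of degree $N$. This is clear for $N=0$. The operators $L_{-1}$ and $L_{-2}$ generate all $L_{-n}$, $n\geq1$, by commutators. For $N\ge1$ it therefore suffices to consider $P=L_{-n}P'$, with $n\in\{1,2\}$ and $P'$ of degree $N-n$. By Lemma~\ref{lem:ward}, induction and~\eqref{eq:omega},
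\[
\Q[L_{-n}P']=(s+N)\,\Q[P']=(s+N)\langle\omega_{N-n},P'\rangle=\langle\omega_N,L_{-n}P'\rangle.
\]
This proves the claim, and in particular $\Q[\omega_N]=\beta_N(s)$.

The functions $(\varphi(x)/x)^s$ are holomorphic in $\D$ and uniformly bounded on compact subsets. We may thus take expectations term by term in~\eqref{eq:expand}, and the resulting series converges for $0<x<1$. Its derivative is $s\cF_s(x)$. Together with~\eqref{eq:mnm1} and~\eqref{eq:cdf}, this proves the proposition.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:ward}}\label{sec:ward}

Put $R_n=D_{-n}-D_0$ for $n=1,2$, and $u_1=2a_1-1$, $u_2=4a_2-a_1^2-1$. By the definition of $D_n$,
\begin{equation}\label{eq:R}
R_1\varphi+u_1\varphi=(1-z)\varphi'-1,\qquad R_2\varphi+u_2\varphi=(1/z-z)\varphi'-1/\varphi-3a_1.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:ward}]
Let $H(K)=\chi(r)P(\varphi)$, where $\chi\ge0$ is smooth, nonzero and compactly supported in $\R_+$. We deform $K$ in two ways, with a parameter $\eps\downarrow0$. Since $r\asymp\mathrm{dist}(0,K)$, only configurations with $r$ in a fixed compact subset of $\R_+$ will contribute. They have finite $\nu$-mass, and by compactness of $\cS$ all error terms below are uniform over them. This justifies differentiating under $\nu$.

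\emph{Step 1: translation.} Translation preserves the capacity, and it preserves $\mu$ as long as the endpoints stay away from $0$. So $\nu[H(K+\eps)]=\nu[H(K)]$ for small $\eps$. We have
\[
\varphi_{K+\eps}(z)=\eps+\varphi_K\big(z+(1-z)\varphi_K^{-1}(-\eps)\big).
\]
By~\eqref{eq:R}, its derivative at $\eps=0$ is $-(R_1\varphi+u_1\varphi)$. Since $R_1\varphi=O(z^2)$, the derivatives of $r$ and $\varphi$ are $-u_1$ and $-r^{-1}R_1\varphi$. Hence $\nu[\chi'(r)u_1P+r^{-1}\chi(r)R_1P]=0$. Use~\eqref{eq:polar} and integrate by parts in $r$ to obtain
\begin{equation}\label{eq:W1}
\Q[R_1P+(s+1)u_1P]=0.
\end{equation}
As $L_{-1}-L_0=R_1+hu_1$, this is the case $n=1$.

\emph{Step 2: removing a slit.} Let $\sigma_\eps=[0,i\sqrt{2\eps}]$. The map $\Phi_\eps(z)=\sqrt{z^2+2\eps}$ sends the channel $\ol\hH\setminus\sigma_\eps$ onto $\ol\hH\setminus[-\sqrt{2\eps},\sqrt{2\eps}]$. It preserves $\capa(K)$, because it is conformal outside $K^*$ and asymptotic to $z$ at infinity. By Lemma~\ref{lem:basic}(ii), for small $\eps$,
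\begin{equation}\label{eq:slit}
\nu[H(K)]=\nu\big[H(\Phi_\eps(K))\,e^{\frac c2\Lambda_\hH(K,\sigma_\eps)};\,K\cap\sigma_\eps=\emptyset\big].
\end{equation}

We first expand $\varphi_{\Phi_\eps(K)}$. The slit $\varphi_K^{-1}(\sigma_\eps)$ has radius $O(\sqrt\eps)$ and half-plane capacity $\eps'=O(\eps)$. Its mapping-out function $\Theta$ satisfies $\Theta^{\pm1}(z)=z\pm\eps'/z+O(\eps^{3/2})$ for $|z|\ge1/4$; see~\cite[Section 3.4]{Law05}. By reflection, $\psi_\eps=\Phi_\eps\circ\varphi_K\circ\Theta^{-1}$ extends to a conformal map from $\C\setminus[\Theta(1),\infty)$ onto $U_{\Phi_\eps(K)}$. On $|z|=1/2$,
\[
\psi_\eps=\varphi_K+\eps/\varphi_K-\eps'\varphi_K'/z+O(\eps^{3/2}).
\]
The integral of $\psi_\eps$ around this circle vanishes, so $\eps'=\eps r^{-2}+O(\eps^{3/2})$. The function $1/\varphi-\varphi'/z$ is holomorphic at $0$, with value $-3a_1$. By the maximum principle,
\[
\psi_\eps=r\varphi+\eps r^{-1}(1/\varphi-\varphi'/z)+O(\eps^{3/2})\qquad\text{for }|z|\le1/2.
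\]
Its zero is $z_0=3a_1\eps r^{-2}+O(\eps^{3/2})$, and $\varphi_{\Phi_\eps(K)}(z)=\psi_\eps\big((1-z)z_0+z\Theta(1)\big)$. So the derivative of $\varphi_{\Phi_\eps(K)}$ at $\eps=0$ is
\[
r^{-1}\big(1/\varphi-\varphi'/z+z\varphi'+3a_1(1-z)\varphi'\big)=-r^{-1}\big((R_2-3a_1R_1)\varphi+(u_2-3a_1u_1)\varphi\big),
\]
where we used~\eqref{eq:R}.

Next we expand the loop mass. The slit $\sigma_v$ has half-plane capacity $v$ and driving function $0$. The decomposition of loops into boundary bubbles (\cite{LW04}, \cite[Sections 5.5--5.6]{Law05}) gives
\[
\Lambda_\hH(K,\sigma_\eps)=-\frac16\int_0^\eps S\big(\varphi_{\Phi_v(K)}^{-1}\big)(0)\,dv=\eps r^{-2}(a_2-a_1^2)+o(\eps).
\]
Here $S$ is the Schwarzian derivative, and $S\varphi(0)=6(a_2-a_1^2)$. Differentiate~\eqref{eq:slit} and integrate by parts in $r$ as in Step 1. The result is
\begin{equation}\label{eq:W2}
\Q\big[(R_2-3a_1R_1)P+(s+2)(u_2-3a_1u_1)P-\tfrac c2(a_2-a_1^2)P\big]=0.
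\end{equation}

\emph{Step 3: the central charge.} Apply~\eqref{eq:W1} to $3a_1P$ and add it to~\eqref{eq:W2}. This gives
\[
\Q\big[R_2P+hu_2P+\big(u_2-3a_1u_1+3R_1a_1\big)P-\tfrac c2(a_2-a_1^2)P\big]=0.
\]
The coefficient of $z^2$ in~\eqref{eq:R} shows that $R_1a_1=3a_2-2a_1^2-a_1$. Therefore
\[
u_2-3a_1u_1+3R_1a_1=13(a_2-a_1^2)-1.
\]
Since $L_{-2}-L_0=R_2+hu_2+\frac{26-c}2(a_2-a_1^2)$, we obtain $\Q[(L_{-2}-L_0-1)P]=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:closed} via SLE}\label{sec:closed}

When every bundle contains one excursion, \eqref{eq:main} involves only $\sfb_1(s)=\sm_1$. This coefficient is elementary.

\begin{proposition}\label{prop:b1}
For $s>0$ and $u=\sqrt{\pi^2\kappa s-\theta^2}$,
\[
\sfb_1(s)=\frac{\pi^2\kappa\sin\theta}{2\theta}\cdot\frac1{\cosh u-\cos\theta}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:closed} given Proposition~\ref{prop:b1}]
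By symmetry, $P_k(\tau)=(k-1)!\,\P_\tau[G_\bB]$ for $\bB=(\{1\},\dots,\{k\})$. By Theorem~\ref{thm:main}, the function
\[
J(t)=t^{k-1}(q)_\infty^{1-c}P_k(\pi/t)/(k-1)!
\]
has Laplace transform $\sfb_1(s)^k$. It is of the form~\eqref{eq:trace}, so it is nondecreasing.

Put $s_0=\theta^2/(\pi^2\kappa)=(1-c)/24$, so that $u=\pi\sqrt{\kappa(s-s_0)}$. For $s>s_0$, the Gegenbauer generating function gives
\[
\sfb_1(s)^k=\Big(\frac{\pi^2\kappa\sin\theta}{\theta}\Big)^k\sum_{n\ge k}C^{(k)}_{n-k}(\cos\theta)\,e^{-nu}.
\]
Each term is a Laplace transform:
\[
e^{-nu}=\int_0^\infty\frac{n\sqrt{\pi\kappa}}{2t^{3/2}}\,e^{s_0t-\pi^2\kappa n^2/(4t)}\,e^{-st}\,dt.
\]
The coefficients grow at most polynomially in $n$, so we can exchange sum and integral. By uniqueness of Laplace transforms, for almost every $t$,
\[
J(t)=\Big(\frac{\pi^2\kappa\sin\theta}{\theta}\Big)^k\frac{\sqrt{\pi\kappa}}{2t^{3/2}}\,e^{(1-c)t/24}\sum_{n\ge k}n\,C^{(k)}_{n-k}(\cos\theta)\,e^{-\pi^2\kappa n^2/(4t)}.
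\]
The left side is monotone and the right side is continuous, so equality holds for all $t$. The modular transformation of $\eta$ reads $(q)_\infty=e^{t/24}\sqrt{2\tau}\,\eta(2i\tau)$. Substituting this and $t=\pi/\tau$ gives~\eqref{eq:closed}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:b1}}

We use two published results. First, take a one-sided restriction sample of exponent $\alpha$ in $(\hH,0,\infty)$, and attach the loop-soup clusters that it meets. Its right boundary is an $\SLE_\kappa(\rho)$ with force point $0^-$, where $\rho>-2$ solves $\alpha=(\rho+2)(\rho+6-\kappa)/(4\kappa)$. This is due to~\cite{LSW03} for $c=0$ and to~\cite{WW13} for $c\in(0,1]$. A Brownian excursion has $\alpha=1$~\cite{LSW03}, which gives $\rho=\kappa-2$.

Second, let $\psi$ map the domain to the right of this $\SLE_\kappa(\kappa-2)$ onto $\hH$, fixing $0$, $1$ and $\infty$. Put $b=\sqrt\kappa/2$, $\vartheta=\theta/(2\pi)=(1-b^2)/2$ and $v=u/(2\pi)$, so that $\vartheta^2+v^2=b^2s$. We apply~\cite[Theorem 1.1]{AHS24} with $\rho_-=\kappa-2$, $\rho_+=0$ and $\lambda=-s$; the parameter $\alpha$ of that theorem is $b+(1+2iv)/b$. It states that, up to a factor independent of $s$,
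\begin{equation}\label{eq:AHS}
\E[\psi'(1)^{-s}]\propto\prod_\pm\frac{\Gamma_b(z_\pm)}{\Gamma_b(z_\pm+2b)},\qquad z_\pm=\frac{1+\vartheta\pm iv}b.
\end{equation}
Here $\Gamma_b$ is the double gamma function, which satisfies $\Gamma_b(z)/\Gamma_b(z+b)=(2\pi)^{-1/2}b^{1/2-bz}\Gamma(bz)$.

\begin{proof}[Proof of Proposition~\ref{prop:b1}]
By~\eqref{eq:mnm1} with $n=0$, we have $\sfb_1(s)=\mu[(4\capa(K))^{-s};\,y(K)>1]$. Condition on the endpoints $x<0$ and $y>1$. Consider the conformal map from the unbounded component of $\hH\setminus K$ onto $\hH$ which fixes $x$, $y$ and $\infty$. By reflection it maps the exterior of $K^*$ onto $\C\setminus[x,y]$. Its multiplier at the fixed point $\infty$ is therefore $4\capa(K)/(y-x)$. Conjugating by the M\"obius map which sends $(y,\infty,x)$ to $(0,1,\infty)$ shows that this multiplier has the law of $\psi'(1)$. Hence
\begin{equation}\label{eq:b1}
\sfb_1(s)=\E[\psi'(1)^{-s}]\int_1^\infty\int_{-\infty}^0\frac{dx\,dy}{(y-x)^{2+s}}=\frac{\E[\psi'(1)^{-s}]}{s(s+1)}.
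\end{equation}
Apply the shift relation twice to each factor in~\eqref{eq:AHS}, and then Euler's reflection formula:
\[
\E[\psi'(1)^{-s}]\propto\prod_\pm\Gamma(1+\vartheta\pm iv)\,\Gamma(2-\vartheta\pm iv)
=\frac{2\pi^2(\vartheta^2+v^2)\big((1-\vartheta)^2+v^2\big)}{\cosh u-\cos\theta}.
\]
The numerator equals $2\pi^2b^4s(s+1)$. So $\sfb_1(s)$ is a constant multiple of $(\cosh u-\cos\theta)^{-1}$. As $s\downarrow0$, \eqref{eq:b1} gives $s\,\sfb_1(s)\to1$, while $\cosh u-\cos\theta\sim\frac{\pi^2\kappa\sin\theta}{2\theta}\,s$. This identifies the constant.
\end{proof}

\end{document}
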